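\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{RHP}{RHP}
\newtheorem{Assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On soliton resolution for the modified Camassa--Holm equation without spectral assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove soliton resolution for the modified Camassa--Holm (mCH) equation
\[
m_t+\left(m(u^2-u_x^2)\right)_x+\kappa u_x=0,\qquad m=u-u_{xx},\qquad \kappa>0,
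\]
for every initial value with $m_0\in L^1(\R)+L^2(\R)$, in particular for every $u_0\in H^2(\R)$. In the usual reciprocal scale $y$ the solution is global. We show that its difference from one exact multi-soliton, possibly of infinite order, tends to zero uniformly on the whole line, and that the same holds for $u_x$. No weight, smallness or genericity is assumed. There may be spectral singularities, infinitely many eigenvalues of any multiplicity, and a singular inner factor in the scattering coefficient $a(z)$. For weighted data without spectral singularities, the difference is $\mathcal{O}(t^{-1/3})$ on the whole line, $\mathcal{O}(t^{-1/2})$ for $y/t$ away from $-1/4$ and $2$, and $\mathcal{O}(t^{-1})$ for $y/t$ away from $[-1/4,2]$.
\end{abstract}

\tableofcontents

\section{Introduction}

The inverse scattering transform suggests that a decaying solution of an integrable equation separates, after a long time, into solitons and dispersing radiation. The standard tools for proving this are the nonlinear steepest descent method of Deift and Zhou \cite{DZ} for Riemann--Hilbert (RH) problems and its $\bar\partial$ version \cite{MM,DMM,BJM}.

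When the spectral problem is not self-adjoint, these methods are normally applied to generic data. This means that the scattering coefficient $a(z)$ has no real zeros (spectral singularities) and finitely many, simple, complex zeros. Smoothness and decay do not guarantee genericity: Zhou \cite{Zhou} found a Schwartz potential of the Zakharov--Shabat system with infinitely many eigenvalues. Kamvissis \cite{K1,K2} treated special non-generic cases of the focusing NLS equation. There has been recent progress beyond the classical hypotheses for the Benjamin--Ono equation \cite{GGM,GG,PT} and the defocusing NLS equation \cite{Chen}, both of which have self-adjoint Lax operators.

This paper concerns the initial value problem for the modified Camassa--Holm (mCH) equation \cite{Fokas,Fuch,OR,Qiao}
\begin{equation}\label{mch}
m_t+\left(m(u^2-u_x^2)\right)_x+\kappa u_x=0,\quad m=u-u_{xx},\qquad u(x,0)=u_0(x),
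\end{equation}
where $u$ is real and $\kappa>0$. After rescaling we take $\kappa=2$. The spectral problem is not self-adjoint, and classical solutions can break in finite time \cite{GLOQ,CLQZ}. Solitons and asymptotic formulas are therefore written parametrically, in a new scale $y$ \cite{Mat,XF}.

Xu and Fan \cite{XF} set up the RH problem for \eqref{mch} and found the asymptotics for solitonless Schwartz data. The work closest to ours is that of Yang and Fan \cite{YF}. For generic $u_0$ in the weighted space $H^{4,2}(\R)$ and fixed $\xi=y/t$, they obtained
\begin{align}
u&=u^r+\mathcal{O}(t^{-1+2\rho}), && \xi\in(-\infty,-\tfrac14)\cup(2,\infty),\label{old1}\\
u&=u^r+f_{11}t^{-1/2}+\mathcal{O}(t^{-3/4}), && \xi\in(-\tfrac14,2),\label{old2}
\end{align}
where $\rho>0$ is small and $u^r$ is a finite multi-soliton depending on $\xi$. Tong and Tian \cite{TT} added, for the same class of data, the Painlev\'e regions around $\xi=-1/4$ and $\xi=2$; see \cite{XYZ} for a nonzero background. Global existence for small weighted data is proved in \cite{YFL}, and the stability of $N$-solitons is studied in \cite{LTT}.

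We remove the genericity, the weight and the restriction on $\xi$. Our only assumption is
\begin{equation}\label{data}
\cE:=\int_\R\Big(\sqrt{1+m_0^2}-1\Big)dx<\infty,\qquad u_0=\tfrac12e^{-|x|}*m_0 .
\end{equation}
It is equivalent to $m_0\in L^1+L^2$, and it says exactly that $x-y$ is bounded. Theorem \ref{main} in Section \ref{secmain} gives one multi-soliton $u^+$, determined by the scattering data, such that
\begin{equation}
\lim_{t\to+\infty}\ \sup_{y\in\R}\,|u(y,t)-u^+(y,t)|=0 .
\end{equation}
It also identifies the wave carried by each ray and its position in the variable $x$. For a class of data containing that of \cite{YF,TT}, Theorem \ref{rate} gives the rates stated in the abstract. In particular, the error in \eqref{old1} becomes $\mathcal{O}(t^{-1})$. We claim no rate under \eqref{data} alone, and we do not recompute the radiation terms found in \cite{XF,YF,TT}.

The proof treats the Jost functions as a normal family of bounded analytic functions and identifies all its limit points. Several ingredients have precedents. The construction of the Jost functions follows the theory of the $SU(2)$ nonlinear Fourier transform \cite{TTT}. A fundamental solution analytic across the real axis was used to handle spectral singularities in \cite{Zhou}. Eckhardt and Teschl \cite{ET} obtained asymptotics for purely discrete spectrum from compactness and a uniqueness theorem, and reflectionless limit points are the subject of Remling's theorem \cite{Rem}.

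The main difficulty is an atom of the singular factor of $a(z)$ at a stationary phase point. An essential singularity of this kind also underlies the rogue wave of infinite order \cite{BLM}. We handle it by a scaling limit of subharmonic functions, in the manner of Eremenko and Sodin \cite{ES}. The limit is unique by an argument borrowed from the theory of harmonic maps into trees \cite{GS,CTV}.

Section \ref{secspec} constructs the global solution and the Jost functions, and Section \ref{secdata} defines the scattering data. Section \ref{secsol} constructs the multi-solitons. Sections \ref{secaway} and \ref{secloc} analyze the limits of the Jost functions away from and near the phase points. Section \ref{secerr} estimates the error for regular data. The main results are collected in Section \ref{secmain}.

\section{The spectral analysis}\label{secspec}

\subsection{Notation and facts from potential theory}

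We write $\sigma_j$ for the Pauli matrices, $J=i\sigma_2=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and $e_1,e_2$ for the standard basis of $\C^2$. Both the Euclidean and the operator norm are denoted by $|\cdot|$, and $\adj M$ is the adjugate of $M$. Put
\[
d\omega(s)=\frac{ds}{\pi(1+s^2)},\qquad P(z)=\frac{\im z}{|z|^2}.
\]
The Hardy spaces $H^2,H^\infty$ of $\C^+$ are taken with respect to $\omega$, so that $\int f\,d\omega=f(i)$; Sobolev spaces are written with their domain. A matrix in $H^\infty$ is \emph{inner} if it is unitary a.e.\ on $\R$. For a finite positive measure $\nu$ on $\R\cup\{\infty\}$ let
\[
\delta[\nu](z)=\exp\Big(i\int\frac{1+sz}{s-z}\,d\nu(s)\Big).
\]
Then $|\delta[\nu]|\le1$ in $\C^+$ and $\delta[\nu](i)=e^{-\|\nu\|}$.

We use the following classical facts; see \cite[\S16.1]{H1} and \cite[\S3.2]{H2} for the first two.
\begin{itemize}
\item[(S1)] Let $f\not\equiv0$ be holomorphic in $\C^+$, scalar or vector valued, with $|f|\le1$. There is a largest measure $\nu=\nu[f]$ with $|f|\le|\delta[\nu]|$. As $\epsilon\downarrow0$, the measures $-\log|f(s+i\epsilon)|\,d\omega(s)$ tend vaguely on $\R$ to $\nu[f]$. For each $s_0\in\R$,
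\[
\epsilon\log|f(s_0+\epsilon w)|\to-(1+s_0^2)\,\nu[f](\{s_0\})\,P(w)\quad\text{in }L^1_{loc}(\C^+).
\]
\item[(S2)] Let $h_n$ be subharmonic in a domain and locally uniformly bounded above. Either $h_n\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{loc}$ to a subharmonic function $h$. Along such a subsequence $\nabla h_n\to\nabla h$ in $L^1_{loc}$, and $\limsup_n\sup_Kh_n\le\sup_Kh$ for compact $K$.
\item[(S3)] A locally bounded subharmonic function belongs to $W^{1,2}_{loc}$, and every point is a Lebesgue point of it.
\item[(S4)] (Lindel\"of's principle.) If $h$ is subharmonic and bounded above in $\C^+$, and $h\le P$, then $h\le0$.
\end{itemize}

\begin{lemma}\label{half}
Let $s_0\in\R$, and let $h$ be continuous on $\{|z-s_0|\le2\rho,\ \im z\ge0\}$ and subharmonic inside. Suppose that $h\le0$ on the diameter and $h\le g$ off the diameter, where $g\ge0$ is superharmonic in $\C^+$. Then, with an absolute constant $C$,
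\[
h(z)\le C\rho^{-1}\im z\;g(z')\qquad\text{for }|z-s_0|\le\rho,\quad|z'-s_0-i\rho|\le\rho/2 .
\]
\end{lemma}
\begin{proof}
Let $\tilde h$ be harmonic in the half-disc with boundary values $\max(h,0)$. Then $h\le\tilde h\le g$. Since $\tilde h\ge0$ vanishes on the diameter, odd reflection and Poisson's formula give $\tilde h(z)\le C\rho^{-1}\im z\,\tilde h(z')$.
\end{proof}

\subsection{The equation in the scale $y$}

Following \cite{Mat,XF}, put $m=\tan\varphi$, $v=u_x$ and $y=x-\int_x^\infty(\sqrt{1+m^2}-1)\,dx'$. For a classical solution, $y$ is constant along the curves $\dot x=u^2-u_x^2$. In the variables $(y,t)$, equation \eqref{mch} becomes
\begin{equation}\label{sys}
u_y=v\cos\varphi,\qquad v_y=u\cos\varphi-\sin\varphi,\qquad\varphi_t=-2v,
\end{equation}
and
\begin{equation}\label{xy}
x(y,t)=y+\int_y^\infty(1-\cos\varphi)\,dy' .
\end{equation}
Under \eqref{data} we have $|\varphi_0|<\pi/2$ a.e.\ and $\int(1-\cos\varphi_0)\,dy=\cE$, so $\varphi_0\in L^2(\R)$.

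\begin{Proposition}
System \eqref{sys} has a unique solution with $\varphi\in C^1(\R;L^2(\R))$, $\varphi(0)=\varphi_0$, and $u,v$ bounded in $y$. It satisfies $u,v\in C(\R;H^1(\R))$ and $\int(1-\cos\varphi)\,dy=\cE$ for all $t$.
\end{Proposition}
\begin{proof}
For $\varphi\in L^2$ the number $\cE(\varphi)=\int(1-\cos\varphi)$ is finite. The only bounded solution of the first two equations is
\[
(u+v)(y)=\int_y^\infty e^{-\int_y^s\cos\varphi}\sin\varphi(s)\,ds,\qquad
(u-v)(y)=\int_{-\infty}^ye^{-\int_s^y\cos\varphi}\sin\varphi(s)\,ds .
\]
The kernels are at most $e^{\cE(\varphi)-|y-s|}$, and $\|\sin\varphi\|_2^2\le2\cE(\varphi)$. So $u,v$ are bounded in $H^1(\R)$ in terms of $\cE(\varphi)$. They are locally Lipschitz functions of $\varphi\in L^2$, because
\[
\|\cos\varphi-\cos\tilde\varphi\|_1\le(\|\varphi\|_2+\|\tilde\varphi\|_2)\|\varphi-\tilde\varphi\|_2 .
\]
Thus $\varphi_t=-2v$ is an ordinary differential equation in $L^2$. Since $(\cos\varphi)_t=2v\sin\varphi=(u^2-v^2)_y$, the quantity $\cE(\varphi)$ is conserved. Hence $\|v\|_2$ stays bounded and the solution is global.
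\end{proof}

From now on \emph{the solution} means this one. As long as a classical solution exists, its graph is the curve $y\mapsto(x(y,t),u(y,t))$. After wave breaking this curve continues it, but need not be a graph; the same happens for the singular solitons in \cite{Mat}. Note that $0\le x-y\le\cE$.

\subsection{The Lax pair and the Jost functions}

Let $k=\frac12(z-z^{-1})$ and $\lambda=\frac12(z+z^{-1})$. System \eqref{sys} is the compatibility condition of
\begin{equation}\label{lax}
\begin{aligned}
\Phi_y&=U\Phi,& U&=\tfrac12\left(-ik\cos\varphi\,\sigma_3+\lambda\sin\varphi\,J\right),\\
\Phi_t&=W\Phi,& W&=\frac{ik}{\lambda^2}\sigma_3-\frac u\lambda J+\frac{ikv}{\lambda}\sigma_1 .
\end{aligned}
\end{equation}
Let $\Phi(z;y,t)$ be the solution with $\Phi(z;0,0)=I$. It is holomorphic for $z\ne0,\pm i$, has determinant one, and is unitary for real $z\neq0$. Define the phase and the velocity
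\[
\theta=k\Big(y-\frac{2t}{\lambda^2}\Big),\qquad
V(z)=\frac{2(1-|k|^2)}{|1+k^2|^2}=\frac{8|z|^2(4|z|^2-|z^2-1|^2)}{|z^2+1|^4}.
\]
Then
\begin{equation}\label{imtheta}
\im\theta=(y-V(z)t)\im k,\qquad \theta'(s)=(y-V(s)t)\,k'(s)\quad(s\in\R\setminus\{0\}).
\end{equation}
On $\R$ the range of $V$ is $[-1/4,2]$. Its critical points there are $0$, $\pm1$ and $\pm2\pm\sqrt3$. They are nondegenerate, with critical values $0$, $2$ and $-1/4$ respectively.

For a matrix $M$ holomorphic near $i$, with $M(i)$ diagonal and positive, we use the reconstruction formulas
\begin{equation}\label{rec}
u+v=-\frac{2M_{12}'(i)}{M_{22}(i)},\qquad u-v=-\frac{2M_{21}'(i)}{M_{11}(i)},\qquad x=y-2\log M_{22}(i).
\end{equation}
The first two do not change when $M$ is multiplied on the right by a diagonal matrix function.

\begin{Proposition}\label{jost}
There is a matrix $\Psi(z;y,t)=(\psi_1,\psi_2)$, holomorphic in $z\in\C^+$, with the following properties.
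\begin{itemize}
\item[(a)] $|\psi_j|\le1$ in $\C^+$ and $|\psi_j|=1$ a.e.\ on $\R$. In $H^2$, $\psi_1\to e_1$ as $y\to-\infty$ and $\psi_2\to e_2$ as $y\to+\infty$.
\item[(b)] With $\Psi^0=(\psi_1^0,\psi_2^0)=\Psi(\cdot\,;0,0)$, we have $\Psi=\Phi\,\Psi^0e^{i\theta\sigma_3/2}$ for $z\neq i$.
\item[(c)] $\Psi(-1/z)=\overline{\Psi(-\bar z)}=\sigma_3\Psi(z)\sigma_3$.
\item[(d)] $\Psi(i)$ is diagonal and positive, $\det\Psi(i)=e^{-\cE/2}$, and \eqref{rec} holds with $M=\Psi$.
\item[(e)] The measures $\nu[\psi_j]$ vanish on $\R\setminus\{0\}$.
\end{itemize}
\end{Proposition}
\begin{proof}
Fix $t$, and let $N(y,y')$, $y\ge y'$, be the propagator of
\begin{equation}\label{feq}
f_y=(U+ik/2)f .
\end{equation}
In $\C^+$ we have $|\im\lambda|\le\im k$, so $|U+U^*|\le\im k$. Hence nonzero solutions satisfy
\begin{equation}\label{contr}
-\im k\le\partial_y\log|f|\le0 .
\end{equation}
Thus $N$ is inner. At $z=i$ it is diagonal, with $N_{11}=\exp(-\frac12\int_{y'}^y(1-\cos\varphi))$. For $y''<y'\le y$ we get
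\begin{align*}
\|N(y,y'')e_1-N(y,y')e_1\|^2_{H^2}&=\|N(y',y'')e_1-e_1\|_{H^2}^2\\
&=2-2N_{11}(y',y'')\big|_{z=i}\le\int_{y''}^{y'}(1-\cos\varphi).
\end{align*}
So $\psi_1=\lim_{y'\to-\infty}N(y,y')e_1$ exists in $H^2$ and has the properties in (a). By \eqref{contr}, for each $z\in\C^+$ it is the only solution of \eqref{feq} that tends to $e_1$ at $-\infty$. We construct $\psi_2$ in the same way from $f_y=(U-ik/2)f$, starting at $+\infty$.

The function $f=e^{i\theta/2}\Phi\psi_1^0$ solves \eqref{feq} and $f_t=(W-ik/\lambda^2)f$. As $y\to-\infty$, $f(y,0)\to e_1$, and $u,v\to0$ locally uniformly in $t$. So $f(y,t)\to e_1$, and $f=\psi_1$. The second column is similar, and (b) follows. The matrix $U$ has the symmetries in (c), which proves (c).

The construction gives
\[
\Psi(i)=\diag\Big(e^{-\frac12\int_{-\infty}^y(1-\cos\varphi)},\ e^{-\frac12\int_y^\infty(1-\cos\varphi)}\Big).
\]
By Cauchy's estimate, $X=\Psi'(i)\Psi(i)^{-1}$ is bounded in $y$. Since $k'(i)=0$ and $\lambda'(i)=1$, it satisfies $2X_y=\cos\varphi\,[\sigma_3,X]+\sin\varphi\,J$. So $-2X_{12}$ and $-2X_{21}$ are bounded solutions of the equations for $u+v$ and $u-v$. This proves (d).

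By \eqref{contr} and (S1), the restriction of $\nu[\psi_1]$ to $\R\setminus\{0\}$ is independent of $y$. Its mass is at most $-\log|\psi_1(i)|$, which tends to $0$ as $y\to-\infty$. The same argument applies to $\psi_2$.
\end{proof}

\section{The scattering data}\label{secdata}

By Proposition \ref{jost}, $a=\det\Psi$ is independent of $(y,t)$, $|a|\le1$, and $a(i)>0$. On $\R$ put $b=(\psi_2^0)^*\psi_1^0$. The columns of $\Psi$ are unit vectors there. Hence, a.e.\ on $\R$, we have $|a|^2+|b|^2=1$ and
\begin{equation}\label{ab}
\psi_1=aJ\bar\psi_2+be^{i\theta}\psi_2,\qquad\psi_2=-aJ\bar\psi_1+\bar be^{-i\theta}\psi_1 .
\end{equation}
Let $\cZ$ be the set of zeros of $a$ in $\C^+$, called eigenvalues, and let $n_\zeta$ be their multiplicities. The canonical factorization of $a$ is
\begin{equation}
a=B\,\delta[\mu],\qquad\mu=\nu[a],
\end{equation}
where $B$ is the Blaschke product of $\cZ$. All Blaschke products are normalized to be positive at $i$. The measure $\mu$ is the sum of $-\log|a|\,d\omega$ and a singular measure. Both $\cZ$ and $\mu$ are invariant under $z\mapsto-1/z$ and $z\mapsto-\bar z$.

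\begin{lemma}\label{type}
$\mu(\{0,\infty\})=0$.
\end{lemma}
\begin{proof}
We have $|a(iR)|\le e^{-R\mu(\{\infty\})}$, and $\mu(\{0\})=\mu(\{\infty\})$. So it suffices to show that $\liminf_{R\to\infty}R^{-1}\log|a(iR)|\ge0$.

Take $t=0$, so that $\cos\varphi>0$ a.e. Put $K=\frac12(R+R^{-1})$ and $L=\frac12(R-R^{-1})$. By symmetry $\psi_1(iR)=(f,-ig)^T$ with $f,g$ real, and \eqref{feq} gives
\[
(f^2-g^2)_y=K\cos\varphi\,(f^2+g^2)-K(f^2-g^2).
\]
Hence $f>|g|$ for all $y$. The angle $\alpha_R=2\arctan(g/f)\in(-\frac\pi2,\frac\pi2)$ satisfies
\[
\partial_y\alpha_R=L\sin\varphi\cos\alpha_R-K\cos\varphi\sin\alpha_R .
\]
Since $a(iR)=\lim_{y\to+\infty}f$ and $f^2\ge f^2-g^2$, we obtain
\begin{equation}\label{fatou}
\frac2K\log|a(iR)|\ge\int_\R\Big(\frac{\cos\varphi}{\cos\alpha_R}-1\Big)dy .
\end{equation}
Let $y$ be a Lebesgue point of $\varphi$ with $|\varphi(y)|<\pi/2$. The functions $s\mapsto\alpha_R(y+s/K)$ are uniformly Lipschitz. Any limit of them as $R\to\infty$ solves $\alpha'=\sin(\varphi(y)-\alpha)$ on $\R$ and satisfies $|\alpha|\le\pi/2$. The only such solution is the constant $\varphi(y)$. So $\alpha_R\to\varphi$ a.e. The integrand in \eqref{fatou} is at least $\cos\varphi-1\in L^1$, and Fatou's lemma finishes the proof.
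\end{proof}

The \emph{jet} of a function at $\zeta\in\cZ$ is the list of its first $n_\zeta$ Taylor coefficients. We write $f\equiv_\zeta g$ if the jets agree. The vectors $\psi_j^0(\zeta)$ are nonzero by \eqref{contr}, and $\det\Psi^0\equiv_\zeta0$. So there is a scalar function $b_\zeta$, holomorphic and nonzero near $\zeta$, with $\psi_1^0\equiv_\zeta b_\zeta\psi_2^0$. Its jet is unique. By Proposition \ref{jost},
\begin{equation}\label{norming}
\psi_1\equiv_\zeta b_\zeta e^{i\theta}\psi_2\quad\text{for all }(y,t),
\end{equation}
\begin{equation}\label{bsym}
b_{-1/\zeta}(-1/z)\equiv_\zeta\overline{b_{-\bar\zeta}(-\bar z)}\equiv_\zeta-b_\zeta(z).
\end{equation}

We now split $a$ according to velocity. For $\xi\in\R$ let
\begin{equation}\label{split}
\mu_1^\xi=\mu|_{\{V<\xi\}}+\gamma(\xi)\,\mu|_{\{V=\xi\}},\qquad\mu_2^\xi=\mu-\mu_1^\xi,\qquad\delta_j^\xi=\delta[\mu_j^\xi].
\end{equation}
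Here $\gamma(2)=\gamma_*$, $\gamma(-\frac14)=1-\gamma_*$, and $\gamma(\xi)=\frac12$ otherwise. The number $\gamma_*\in[0,1]$ is an absolute constant defined in Section \ref{secloc}. We do not compute it; it matters only when $\mu$ has an atom at a critical point of $V$.

Let $B_1^\xi$, $B_0^\xi$ and $B_2^\xi$ be the Blaschke products of the eigenvalues with $V(\zeta)<\xi$, $V(\zeta)=\xi$ and $V(\zeta)>\xi$. Put $T_j^\xi=\delta_j^\xi B_j^\xi$ for $j=1,2$. The modified data are
\begin{equation}\label{Dplus}
\cD^+=\Big\{\zeta,\ n_\zeta,\ b_\zeta\,\delta_2^{V(\zeta)}/\delta_1^{V(\zeta)}\Big\}_{\zeta\in\cZ},\qquad
\cD^\xi=\Big\{\zeta,\ n_\zeta,\ b_\zeta\,T_2^\xi/T_1^\xi\Big\}_{\zeta\in\cZ,\ V(\zeta)=\xi}.
\end{equation}
Since $V$ is invariant under both symmetries, the modified functions still satisfy \eqref{bsym}.

\section{The asymptotic multi-soliton solutions}\label{secsol}

Let $\cD=\{\zeta,n_\zeta,c_\zeta\}$ be one of the collections \eqref{Dplus}, or a symmetric part of one. Let $B_\cD$ be its Blaschke product.

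\begin{RHP}\label{rhp}
Find a matrix function $\Theta(z)=\Theta(z;y,t)$ on $\C^+$ with the following properties.

$\blacktriangleright$ Analyticity: $\Theta$ is inner and $\det\Theta=B_\cD$.

$\blacktriangleright$ Normalization: $\Theta(i)$ is positive definite.

$\blacktriangleright$ Coupling conditions: $\Theta e_1\equiv_\zeta c_\zeta e^{i\theta}\,\Theta e_2$ at each $\zeta$ in $\cD$.
\end{RHP}

For finitely many simple zeros, $\Theta\diag(1/B_\cD,1)$ is, up to a constant left factor, the solution of the usual reflectionless RH problem \cite{XF,YF}. Its residue constants are $c_\zeta(\zeta)/B_\cD'(\zeta)$.

\begin{lemma}\label{rigid}
Let $\Theta$ and $\hat\Theta$ be inner, with determinant $B_\cD$, and positive definite at $i$. If $\Theta\adj\hat\Theta\equiv_\zeta0$ at each zero of $B_\cD$, then $\Theta=\hat\Theta$.
\end{lemma}
\begin{proof}
The matrix $X=\Theta\hat\Theta^{-1}$ lies in $H^\infty$ and has boundary values in $SU(2)$. So $\bar X=J^{-1}XJ$ also lies in $H^\infty$, and $X$ is constant. Uniqueness of the polar decomposition at $z=i$ gives $X=I$.
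\end{proof}

We shall also use the equality case of Hadamard's inequality. A holomorphic matrix whose columns have length at most one, and whose determinant is a Blaschke product, is inner.

\begin{Proposition}\label{sol}
RHP \ref{rhp} has a unique solution, and $\Theta(i)$ is diagonal. The functions $u,v,x$ obtained from \eqref{rec} with $M=\Theta$ solve \eqref{sys} and \eqref{xy}, with $\varphi$ defined modulo $2\pi$.
\end{Proposition}
\begin{proof}
The entries of $\Theta\adj\hat\Theta$ are, up to sign, determinants formed from a row of $\Theta$ and a row of $\hat\Theta$. For two solutions their jets vanish, so uniqueness follows from Lemma \ref{rigid}. By uniqueness, a solution has the symmetries of Proposition \ref{jost}(c). Hence $\Theta(i)$ is diagonal, and $\Theta'(i)$ is real and off-diagonal.

\emph{Finite data.} Start from $\Theta=I$ and add one zero at a time. Suppose that the condition at $\zeta$ holds to order $n$ and that $\det\Theta$ vanishes there to order exactly $n$. Then $\Theta(e_1-c_\zeta e^{i\theta}e_2)=(z-\zeta)^ng(z)$ with $g(\zeta)\ne0$. Multiply $\Theta$ on the left by $I-\Pi+\frac{z-\zeta}{z-\bar\zeta}\Pi$, where $\Pi$ is the orthogonal projection onto $g(\zeta)$. This raises the order by one and preserves the other conditions. A final constant unitary factor gives the normalization. The result is rational in $z$ and smooth in $(y,t)$.

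We now apply the dressing argument to $Y=\Theta e^{-i\theta\sigma_3/2}$. It satisfies $Ye_1\equiv_\zeta c_\zeta Ye_2$, and so do $Y_y$ and $Y_t$. Hence the rational matrices $Y_yY^{-1}$ and $Y_tY^{-1}$ have no poles at the points $\zeta$. They are traceless and skew-Hermitian on $\R$, so they have no poles at the points $\bar\zeta$ either.

The matrix $Y_yY^{-1}$ has only simple poles, at $0$ and $\infty$, and its coefficient of $z$ has eigenvalues $\pm i/4$. The symmetries then force it to have the form $U$ in \eqref{lax}. The matrix $Y_tY^{-1}$ has poles only at $\pm i$, and by \eqref{rec} its principal parts are those of $W$. The difference is a constant matrix which is skew-Hermitian and, by the symmetries, real and diagonal. So it is zero. Compatibility gives \eqref{sys}, and the $y$-equation at $z=i$ gives $x_y=\cos\varphi$.

\emph{Infinite data.} Exhaust $\cD$ by finite symmetric parts, with solutions $\Theta_N$. Every locally uniform limit point of $\Theta_N$ solves RHP \ref{rhp}. By Montel's theorem and uniqueness, $\Theta_N\to\Theta$. Hence $u_N$, $v_N$ and $x_N-y$ converge pointwise and boundedly. Let $\chi$ be a weak-$*$ limit of $e^{i\varphi_N}$.

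Write the last equation of \eqref{sys} as $(e^{i\varphi})_t=-2ive^{i\varphi}$. Then \eqref{sys}, the identity $x_y=\cos\varphi$ and equation \eqref{feq} for $\Theta_Ne_1$ are affine in $(\cos\varphi,\sin\varphi)$. So they pass to the limit, with $\chi$ in place of $e^{i\varphi}$. In the limit $|U+U^*|\le|\chi|\im k$, which gives
\[
|B_\cD|\le\inf_y|\Theta e_1|\le\exp\Big(-\tfrac12\im k\int(1-|\chi|)\,dy\Big).
\]
Since $\nu[B_\cD]=0$, it follows that $|\chi|=1$ a.e.

In both cases, any limit of $\Theta$ as $y\to+\infty$ has first column divisible by $B_\cD$. By Lemma \ref{rigid} it equals $\diag(B_\cD,1)$. So $x-y\to0$, and \eqref{xy} holds.
\end{proof}

We call these solutions \emph{multi-solitons}. Those with data $\cD^+$ and $\cD^\xi$ are denoted by $(\Theta^+,u^+,v^+,x^+)$ and $(\Theta^\xi,u^\xi,v^\xi,x^\xi)$. Empty data give $u=v=0$ and $x=y$.

\begin{lemma}\label{jets}
Fix $\zeta\in\cZ$ and let $t\ge1$. The following hold for some $c>0$.
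\begin{itemize}
\item[(a)] The jet of $\psi_1$ at $\zeta$ is $\mathcal{O}(e^{-ct^{1/3}})$ for $y-V(\zeta)t\ge t^{1/3}$. The same is true of $\psi_2$ for $y-V(\zeta)t\le-t^{1/3}$.
\item[(b)] Let $\Theta$ solve RHP \ref{rhp} with $c_\zeta=b_\zeta\tau$, and let $d_1,d_2$ be holomorphic and nonzero near $\zeta$. Each entry of $\Psi\diag(d_1,d_2)^{-1}\adj\Theta$ has the same jet at $\zeta$ as
\[
G\cdot(1/d_1-\tau/d_2).
\]
Here $G$ is holomorphic with $|G|\le1$ in $\C^+$, and its jet is $\mathcal{O}(e^{-ct^{1/3}})$ for $|y-V(\zeta)t|\ge t^{1/3}$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{imtheta}, the jet of $e^{\pm i\theta}$ is $\mathcal{O}\big((|y|+t)^{n_\zeta}e^{\mp(y-V(\zeta)t)\im k(\zeta)}\big)$. With \eqref{norming} this gives (a), and the same statement holds for the columns of $\Theta$.

An entry in (b) has the form $\pm(F_1G_2/d_1-F_2G_1/d_2)$, where $(F_1,F_2)$ is a row of $\Psi$ and $(G_1,G_2)$ is a row of $\Theta$. The coupling conditions give $F_2G_1\equiv_\zeta\tau F_1G_2$. Take $G=\pm F_1G_2$.
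\end{proof}

\section{Limits of the Jost functions away from phase points}\label{secaway}

In this section and the next we fix a sequence $(y_n,t_n)$ such that
\begin{equation}\label{seq}
t_n\to+\infty,\qquad y_n/t_n\to\xi\in[-\infty,\infty],\qquad\Psi_n:=\Psi(\cdot\,;y_n,t_n)\to\Psi_\infty
\end{equation}
locally uniformly in $\C^+$. By Montel's theorem, every sequence with $t_n\to+\infty$ has such a subsequence. We write $\psi_j^n,\Phi_n,\theta_n$ for the values at $(y_n,t_n)$, and put
\[
\Psi_\infty=(\psi_1^\infty,\psi_2^\infty),\qquad\mu_j=\nu[\psi_j^\infty].
\]
Since $\det\Psi_\infty=a$, we have $|a|\le|\psi_1^\infty||\psi_2^\infty|\le|\delta[\mu_1+\mu_2]|$. Hence
\begin{equation}\label{upper}
\mu_1+\mu_2\le\mu .
\end{equation}
Our aim is to prove equality. Let
\[
I_1=\{s\in\R\setminus\{0\}:V(s)<\xi\},\qquad I_2=\{s\in\R\setminus\{0\}:V(s)>\xi\}.
\]
The finitely many remaining points of $\R\setminus\{0\}$ are the \emph{phase points}.

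\begin{Proposition}\label{away}
$\mu_j\ge\mu$ on $I_j$ for $j=1,2$.
\end{Proposition}
\begin{proof}
Proposition \ref{jost}(b) gives
\begin{equation}\label{transfer}
a\,e^{i\theta_n/2}\Phi_n=\Psi_n\diag(1,e^{i\theta_n})\adj\Psi^0 .
\end{equation}
The right side is a sum of two rank-one matrices, with norms $|\psi_1^n||\psi_2^0|$ and $|e^{i\theta_n}||\psi_2^n||\psi_1^0|$.

Let $s_0\in I_1$. By \eqref{imtheta}, in a small half-disc centered at $s_0$ we have $\im\theta_n\ge ct_n\im z$ for large $n$. There the subharmonic function $h=\log|e^{i\theta_n/2}\Phi_n|$ is at most $\log(2/|a|)$. It is continuous up to the diameter and vanishes on it. Lemma \ref{half} gives $h\le C\im z$ near $s_0$, with $C$ independent of $n$. Letting $n\to\infty$ in \eqref{transfer}, we obtain
\[
|\psi_1^\infty||\psi_2^0|\le|a|\,e^{C\im z}\quad\text{near }s_0 .
\]
By (S1), $\mu_1+\nu[\psi_2^0]\ge\mu$ near $s_0$. The second term vanishes there by Proposition \ref{jost}(e). For $s_0\in I_2$, multiply \eqref{transfer} by $e^{-i\theta_n}$ and argue in the same way.
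\end{proof}

\section{A local model near phase points}\label{secloc}

It remains to see how an atom of $\mu$ at a phase point is shared between the two columns.

\subsection{The model problem}

Let $\mathcal{Y}\subset\R^3$ be the set of all permutations of the vectors $(M,M,-M)$, $M\ge0$. It is a union of three rays. Let $Q\ne0$ be a real polynomial with $Q(0)=0$, and put $H=\frac12\im Q$. A \emph{$Q$-triple} is a map $h=(h_1,h_2,h_3):\C^+\to\mathcal{Y}$ with subharmonic components such that
\begin{equation}\label{triple}
|h_1-H|\le P/2,\qquad|h_2+H|\le P/2,\qquad\sup_{|w|<1}|h_3+P/2|<\infty .
\end{equation}

\begin{lemma}\label{unique}
There is at most one $Q$-triple.
\end{lemma}
\begin{proof}
Let $h,\tilde h$ be two, and put $D=\max_j|h_j-\tilde h_j|$. The difference of two points of $\mathcal{Y}$ is a permutation of
\[
(M-M',\,M-M',\,M'-M)\quad\text{or}\quad(M-M',\,M+M',\,-M-M').
\]
Hence
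\begin{equation}\label{D}
D=\max_j(h_j-\tilde h_j)=\max_j(\tilde h_j-h_j)=\max_{j=1,2}|h_j-\tilde h_j|\le P .
\end{equation}

The set $\{\tilde h_l<0\}$ is open, and on it the other two components equal $-\tilde h_l$. So $\tilde h$ is harmonic near each point where $\tilde h\ne0$. By \eqref{D}, $D$ is subharmonic near such a point. The same holds where $h\ne0$. At a common zero of $h$ and $\tilde h$, the function $D$ vanishes and is continuous, because $0\le D\le\max_jh_j+\max_j\tilde h_j$. The sub-mean inequality is trivial there. Thus $D$ is subharmonic in $\C^+$.

For $|w|<1$ and $j=1,2$, \eqref{triple} gives $0\le h_j+h_3\le C$. So $h-(P,P,-P)/2$ is bounded there, and likewise for $\tilde h$. For $|w|\ge1$ we have $P\le1$. Hence $D$ is bounded, and (S4) gives $D=0$.
\end{proof}

Given a $Q$-triple, put $\eta_1=h_1-H-P/2$ and $\eta_2=h_2+H-P/2$, so that $-P\le\eta_j\le0$. Define
\[
\gamma_j(Q,R)=-\frac{2R}\pi\int_0^\pi\eta_j(Re^{i\phi})\sin\phi\,d\phi\in[0,1],\qquad\gamma_j(Q)=\limsup_{R\to\infty}\gamma_j(Q,R).
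\]
The function $\eta_1+\eta_2+P=h_1+h_2$ lies between $0$ and $P$. It vanishes unless $h_1=h_2$, and $h_1=h_2$ forces $|\im Q|\le P$. On $|w|=R$, this last inequality holds on a set whose angular measure tends to zero as $R\to\infty$. So $\gamma_1(Q,R)+\gamma_2(Q,R)\to1$, and
\begin{equation}\label{sumgamma}
\gamma_1(Q)+\gamma_2(Q)\ge1 .
\end{equation}

Exchanging $h_1$ and $h_2$ turns a $Q$-triple into a $(-Q)$-triple. For $Q=\pm w^2$, the reflection $w\mapsto-\bar w$ does the same. Lemma \ref{unique} therefore gives, whenever the triples exist,
\begin{equation}\label{gammasym}
\gamma_1(\pm w^2)=\gamma_2(\pm w^2),\qquad\gamma_2(-w^3)=\gamma_1(w^3).
\end{equation}
We define $\gamma_*=\gamma_1(w^3)$. If no $w^3$-triple exists, the next proposition shows that the value of $\gamma_*$ is never used, and we set it equal to $1/2$.

\subsection{The scaling limit}

\begin{Proposition}\label{atom}
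Let $s_0$ be a phase point with $\mu(\{s_0\})>0$. Then $(\mu_1+\mu_2)(\{s_0\})=\mu(\{s_0\})$. If $|y_n-\xi t_n|\le t_n^{1/3}$ for all $n$, then $\mu_1(\{s_0\})=\gamma(\xi)\mu(\{s_0\})$.
\end{Proposition}
\begin{proof}
We pass to subsequences freely, since this does not change $\Psi_\infty$. Limits in $L^1_{loc}$ may therefore also be taken a.e.

\emph{Step 1: the scale.} Write $\theta_n=(y_n-\xi t_n)k+t_n\vartheta$, where $\vartheta=k(\xi-2\lambda^{-2})$. On the real line $\vartheta'=(\xi-V)k'$ and $k'>0$. So
\[
\vartheta(z)-\vartheta(s_0)\sim\beta(z-s_0)^r,\qquad\beta\in\R\setminus\{0\}.
\]
Here $r=3$ and $\beta>0$ if $\xi=2$; $r=3$ and $\beta<0$ if $\xi=-1/4$; and $r=2$ otherwise. Put $\varkappa=(1+s_0^2)\mu(\{s_0\})$, and define $\epsilon_n>0$ by
\[
|y_n-\xi t_n|\,\epsilon_n^2+|\beta|\,t_n\epsilon_n^{r+1}=\varkappa .
\]
Then $\epsilon_n=\mathcal{O}(t_n^{-1/4})$. Let $z=s_0+\epsilon_nw$. Along a subsequence, $\frac{\epsilon_n}{\varkappa}(\theta_n(z)-\theta_n(s_0))$ converges locally uniformly in $\C$ to a real polynomial $Q(w)\ne0$. If $|y_n-\xi t_n|\le t_n^{1/3}$, then
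\begin{equation}\label{Q}
Q(w)=\operatorname{sgn}(\beta)\,w^r .
\end{equation}

For a function $f$, possibly depending on $n$, write
\[
\cL f(w)=\frac{\epsilon_n}\varkappa\log|f(s_0+\epsilon_nw)| .
\]
By (S1), $\cL a\to-P$. We have $\cL\psi_j^n\le0$ and $\cL a\le\cL\psi_1^n+\cL\psi_2^n$. By (S2) we may assume that $\cL\psi_j^n\to\eta_j$, where $\eta_j$ is subharmonic and $-P\le\eta_j\le0$.

For $|w|\le2$, \eqref{transfer} gives $\log|\Phi_n|\le C/\epsilon_n-\log|a|$. Apply Lemma \ref{half} with $\rho=\epsilon_n$ and average over $z'$. Since $\cL a$ is bounded in $L^1_{loc}$ and $|\Phi_n^{-1}|=|\Phi_n|$, we get
\begin{equation}\label{Phibound}
\cL(\Phi_n^{\pm1})\le C\qquad(|w|\le1,\ \im w>0).
\end{equation}

\emph{Step 2: three solutions.} Choose a constant unit row vector $\ell$ such that $g_j=\ell\psi_j^0$ satisfies $\cL g_j\to0$ for $j=1,2$. This is possible. Indeed $\cL\psi_j^0\to0$ by Proposition \ref{jost}(e), so by (S1) at most one direction $\ell$ fails for each $j$. Put
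\[
f_1=g_2e^{-i\theta_n/2}\psi_1^n,\qquad f_2=-g_1e^{i\theta_n/2}\psi_2^n,\qquad f_3=-f_1-f_2 .
\]
By Proposition \ref{jost}(b),
\begin{equation}\label{f3}
f_3=\Phi_n(g_1\psi_2^0-g_2\psi_1^0)=-a\,\Phi_nJ\ell^T .
\end{equation}
Below, $(j,j',l)$ is a cyclic permutation of $(1,2,3)$. The three determinants $\det(f_j,f_{j'})$ all equal $d=-g_1g_2a$, and $\cL d\to-P$. Since $|d|\le|f_j||f_{j'}|$, (S2) lets us assume that
\[
\cL f_j+P/2\to h_j\quad(j=1,2,3),\qquad p_l:=h_j+h_{j'}\ge0 .
\]
The $h_j$ are subharmonic. They are locally bounded because $p_l\ge0$. We have $h_1=\eta_1+H+P/2$ and $h_2=\eta_2-H+P/2$. Together with \eqref{Phibound} and \eqref{f3}, this gives \eqref{triple}.

In particular $p_3\le P$, and $p_1$ is bounded for $|w|<1$. So $p_*=\min_lp_l$ satisfies
\begin{equation}\label{pstar}
0\le p_*\le\min(P,C).
\end{equation}
Also, since $f_1+f_2+f_3=0$, the maximum of $h_1,h_2,h_3$ is attained at least twice a.e.

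\emph{Step 3: $\nabla h_j=\nabla h_{j'}$ a.e.\ on $\{p_l>0\}$.} Let $A_n=(\partial_wf_1,\partial_wf_2)(f_1,f_2)^{-1}$. Then $\partial_wf_j=A_nf_j$ for all three $j$. So for each cyclic permutation,
\[
d\cdot A_n=(\partial_wf_j,\partial_wf_{j'})\adj(f_j,f_{j'}).
\]
This matrix is holomorphic. By Cauchy's estimate, its norm on a disc of radius $\rho$ is at most $2\rho^{-1}\sup|f_j|\sup|f_{j'}|$, where the suprema are over the doubled disc. By (S2) we may assume that $\cL(d\cdot A_n)+P\to\alpha$, with $\alpha$ subharmonic or identically $-\infty$.

Apply the last assertion of (S2) to $\cL f_j$ and $\cL f_{j'}$ on the doubled disc, and then let $\rho\to0$. By upper semicontinuity, $\alpha\le p_l$ for every $l$. Now \eqref{pstar} and (S4) give $\alpha\le0$. Since $\cL d\to-P$, we conclude that $\limsup_n\cL A_n\le0$ a.e.

Let $\Pi_j$ be the orthogonal projection onto $f_j$. Then
\[
\partial_w\log|f_j|^2=\operatorname{tr}(A_n\Pi_j),\qquad|\Pi_j-\Pi_{j'}|=\frac{|d|}{|f_j||f_{j'}|}.
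\]
So at almost every point,
\[
|\nabla\cL f_j-\nabla\cL f_{j'}|\le C\epsilon_n\frac{|A_n||d|}{|f_j||f_{j'}|}\le\exp\Big(\frac{\varkappa}{\epsilon_n}\big(-p_l+o(1)\big)\Big).
\]
The claim follows, because the gradients converge by (S2).

\emph{Step 4: $h$ is a $Q$-triple.} By Step 3 and (S3), $\nabla p_*=\nabla p_1$ a.e.\ on $\{p_*>0\}$. Let $0\le\chi\in C_c^\infty(\C^+)$ and $\tau>0$. Testing $\Delta p_1\ge0$ against $\chi\min(p_*/\tau,1)\in W^{1,2}$ gives
\[
\int\min(p_*/\tau,1)\,\nabla p_*\cdot\nabla\chi\le-\frac1\tau\int_{\{0<p_*<\tau\}}\chi|\nabla p_*|^2\le0 .
\]
Let $\tau\to0$, and recall that $\nabla p_*=0$ a.e.\ on $\{p_*=0\}$. We obtain $\Delta p_*\ge0$. By \eqref{pstar} and (S4), $p_*=0$ a.e.

Thus, almost everywhere, the two largest components of $h$ are equal and the two smallest have sum zero. This means that $h\in\mathcal{Y}$ a.e. Since $\mathcal{Y}$ is closed and every point is a Lebesgue point, $h\in\mathcal{Y}$ everywhere.

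\emph{Step 5: return to the original scale.} Fix $z\in\C^+$ and $R>0$, and put $\rho=\epsilon_nR$. Consider the part of $\C^+$ outside the disc of radius $\rho$ about $s_0$. Its harmonic measure at $z$ has, on the arc $s_0+\rho e^{i\phi}$, the density
\[
\tfrac2\pi\rho\,P(z-s_0)\sin\phi\,\big(1+\mathcal{O}(\rho)\big)\,d\phi .
\]
Since $\log|\psi_j^n|$ is subharmonic and nonpositive,
\[
\log|\psi_j^n(z)|\le\big(1+\mathcal{O}(\rho)\big)\,\varkappa P(z-s_0)\,\frac{2R}\pi\int_0^\pi\cL\psi_j^n(Re^{i\phi})\sin\phi\,d\phi .
\]
By (S2), $\limsup_n\cL\psi_j^n\le\eta_j$ at every point. Fatou's lemma gives
\[
\log|\psi_j^\infty(z)|\le-\varkappa\,\gamma_j(Q,R)\,P(z-s_0).
\]
Hence $\mu_j(\{s_0\})\ge\gamma_j(Q)\mu(\{s_0\})$ for $j=1,2$. By \eqref{upper} and \eqref{sumgamma}, both inequalities are equalities and $\gamma_1(Q)+\gamma_2(Q)=1$. This proves the first assertion. The second follows from \eqref{Q} and \eqref{gammasym}.
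\end{proof}

\begin{Proposition}\label{limit}
For every sequence \eqref{seq} we have $\mu_1+\mu_2=\mu$ and
\[
\Psi_\infty=\Theta_\infty\diag(\delta[\mu_1],\delta[\mu_2]),
\]
where $\Theta_\infty$ is inner, $\det\Theta_\infty=B$, and $\Theta_\infty(i)$ is diagonal and positive. If $\xi\in\R$ and $|y_n-\xi t_n|\le t_n^{1/3}$ for infinitely many $n$, then $\mu_j=\mu_j^\xi$.
\end{Proposition}
\begin{proof}
The statements about the measures follow from \eqref{upper}, Lemma \ref{type}, and Propositions \ref{away} and \ref{atom}. By (S1), the columns $\psi_j^\infty/\delta[\mu_j]$ have length at most one. Their determinant is $a/\delta[\mu]=B$, so they form an inner matrix.
\end{proof}

\section{The error function for regular data}\label{secerr}

The following assumption is used only in this section and in Theorem \ref{rate}.

\begin{Assumption}\label{reg}
The set $\cZ$ is finite, $B/a\in H^\infty$, $b\in H^1(-1,1)$ and $b(0)=0$.
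\end{Assumption}

Suppose that $m_0\in H^{2,1}(\R)$, that is, $(1+|x|)\partial_x^jm_0\in L^2$ for $j\le2$. Then $a$ is continuous on the closed half-plane, $a(0)=a(\infty)=1$, and $b\in H^1(-1,1)$. See \cite[\S2]{YFL}, and \cite{YF} for $u_0\in H^{4,2}(\R)$. The Jost functions there differ from ours by a unitary factor independent of $z$. For such data, Assumption \ref{reg} says only that $a$ has no real zeros. Multiple eigenvalues are allowed.

Now let $t\ge1$ and $\xi=y/t$, and define $I_1,I_2$ as in Section \ref{secaway}. Fix $\varepsilon>0$ and put
\begin{equation}\label{p}
p=\begin{cases}
1,&\text{if }\dist(\xi,[-\frac14,2])\ge\varepsilon,\\
2,&\text{if }-\frac14+\varepsilon\le\xi\le2-\varepsilon,\\
3,&\text{otherwise.}
\end{cases}
\end{equation}
Constants may depend on $\varepsilon$ and on the data, but not on $(y,t)$.

\begin{lemma}\label{osc}
If $g$ has bounded variation and $f\in H^\infty$, then
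\[
\Big|\int_{I_1}gfe^{i\theta}d\omega\Big|+\Big|\int_{I_2}gfe^{-i\theta}d\omega\Big|\le C\big(\|g\|_\infty+\operatorname{Var}g\big)\|f\|_\infty\,t^{-1/p}.
\]
\end{lemma}
\begin{proof}
We treat $I_1$; the other integral is similar. The map $z\mapsto-1/z$ preserves $\theta$, $V$, $\omega$ and $H^\infty$, so we may work in $[-1,1]$. After an integration by parts, it suffices to take $g=1$ and to integrate over an open interval $\Gamma\subset I_1\cap[-1,1]$ containing no critical point of $V$.

For $s\in\Gamma$, let $d(s)$ be the distance to the endpoints of $\Gamma$, and let $\rho(s)$ be the distance to the critical points. Then $d\le\rho\le|s|$. Since $V$ is monotone on $\Gamma$ and $|V'|\ge c\rho$, we have $\xi-V(s)\ge c\,d\rho$. Near $[-1,1]$ the function $V$ is smooth and even in $\im z$, so $|V(s+i\eta)-V(s)|\le C\eta^2$. For $0\le\eta\le c_0d(s)$, with $c_0$ small, \eqref{imtheta} therefore gives
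\[
\im\theta(s+i\eta)\ge c\,t\,\eta\,\frac{\xi-V(s)}{s^2}\ge c\,t\,\eta\,d(s)^{p-1}.
\]
The last inequality is clear for $p=1$ and $p=3$. For $p=2$, we use that $\xi-V\ge\varepsilon/2$ near the nonzero critical points and that $\rho\ge c|s|$ elsewhere.

Deform $\Gamma$ to the curve $s+ic_0d(s)$. The integral is then at most
\[
C\|f\|_\infty\int_\Gamma e^{-ctd(s)^p}ds\le C\|f\|_\infty t^{-1/p}.\qedhere
\]
\end{proof}

Put $\Lambda=\diag(\delta_1^\xi,\delta_2^\xi)$, and define the error function
\begin{equation}\label{E}
E=\Psi\Lambda^{-1}(\Theta^+)^{-1}.
\end{equation}

\begin{Proposition}\label{err}
Under Assumption \ref{reg}, $|E(i)-I|+|E'(i)|\le Ct^{-1/p}$.
\end{Proposition}
\begin{proof}
Since $|a/B|\le|\delta_j^\xi|\le1$, the matrices $\Lambda^{\pm1}$ are uniformly bounded. So $E=E_0+E_1$, where $E_0\in H^\infty$ and $E_1$ is the sum of the principal parts of $E$ at the points of $\cZ$.

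We first show that the coefficients of $E_1$ are $\mathcal{O}(t^{-1/p})$. Apply Lemma \ref{jets}(b) to $BE=\Psi\Lambda^{-1}\adj\Theta^+$. If $|y-V(\zeta)t|\ge t^{1/3}$, the jet at $\zeta$ is $\mathcal{O}(e^{-ct^{1/3}})$. Otherwise it is at most
\[
C\|\mu_1^\xi-\mu_1^{V(\zeta)}\|\le C\mu\{|V-\xi|\le t^{-2/3}\}.
\]
On $[-1,1]$ we have $d\mu=-\frac12\log(1-|b|^2)\,d\omega\le C|s|\,ds$, and the rest of the line is covered by symmetry. The critical points of $V$ are nondegenerate, and $|s|\le C|V'(s)|$ near $0$. So for large $t$ the bound is $\mathcal{O}(t^{-1/3})$ if $p=3$, $\mathcal{O}(t^{-2/3})$ if $p=2$, and zero if $p=1$.

Next, $|\delta_j^\xi|$ equals $|a|$ a.e.\ on $I_j$ and equals $1$ a.e.\ elsewhere. By \eqref{ab}, on $\R$ the matrix $E$ is the sum of an $SU(2)$-valued function and
\[
F=\begin{cases}
b\bar Be^{i\theta}\,(\psi_2,0)\,\Lambda^{-1}\adj\Theta^+&\text{on }I_1,\\
\bar b\bar Be^{-i\theta}\,(0,\psi_1)\,\Lambda^{-1}\adj\Theta^+&\text{on }I_2 .
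\end{cases}
\]
The function $b$ has bounded variation, because $b(-1/s)=-b(s)$. Let $\varsigma=(z-i)/(z+i)$. Lemma \ref{osc} gives $\int F\varsigma^{l}d\omega=\mathcal{O}(t^{-1/p})$ for $l=0,\pm1$.

The involution $X^\sharp=J\bar XJ^{-1}$ fixes every element of $SU(2)$, so $E-E^\sharp=F-F^\sharp$. Integrating this identity against $d\omega$ and against $\bar\varsigma\,d\omega$ gives
\[
E_0(i)-E_0(i)^\sharp=\mathcal{O}(t^{-1/p}),\qquad2iE_0'(i)=\mathcal{O}(t^{-1/p}).
\]
By the first step, the same bounds hold for $E$. Finally, $E(i)=\diag(q,1/q)$ with $q>0$, and $E(i)^\sharp=\diag(1/q,q)$. So $q=1+\mathcal{O}(t^{-1/p})$.
\end{proof}

\section{Soliton resolution for the mCH equation}\label{secmain}

Recall that $v$ represents $u_x$, and that the multi-solitons below are those of Proposition \ref{sol} with the data \eqref{Dplus}.

\begin{theorem}\label{main}
Let $m_0\in L^1(\R)+L^2(\R)$ be real, and let $u,v,x$ be the solution of \eqref{mch} in the scale $y$. Then the following hold as $t\to+\infty$.

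1. On the whole line,
\[
\sup_{y\in\R}\big(|u-u^+|+|v-v^+|\big)(y,t)\to0 .
\]

2. For every $\xi\in\R$,
\[
\sup_{|y-\xi t|\le t^{1/3}}\Big(|u-u^\xi|+|v-v^\xi|+\big|x-x^\xi+2\log T_2^\xi(i)\big|\Big)\to0 .
\]

3. Let $\mathcal{V}\subset\R$ be finite, and let $B_{\mathcal V}$ be the Blaschke product of the eigenvalues with $V(\zeta)\notin\mathcal{V}$. Then
\[
\limsup_{t\to+\infty}\ \sup_{\dist(y,\,t\mathcal{V})\ge t^{1/3}}\big(|u|+|v|\big)\le\big(B_{\mathcal V}(i)^{-2}-1\big)^{1/2}.
\]
The right side tends to $0$ as $\mathcal{V}$ exhausts $V(\cZ)$.

4. We have $\sup_y(|u|+|v|)\to0$ if and only if $\cZ=\emptyset$.
\end{theorem}
\begin{proof}
It suffices to prove parts 1--3 along sequences \eqref{seq}. We use the notation of Proposition \ref{limit}.

1. We may assume that $\Theta^+(\cdot\,;y_n,t_n)\to\hat\Theta$. This limit is inner, has determinant $B$, and is positive definite at $i$. Fix $\zeta\in\cZ$, and apply Lemma \ref{jets}(b) with $d_j=\delta[\mu_j]$ and $\tau=\delta_2^{V(\zeta)}/\delta_1^{V(\zeta)}$.

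If $|y_n-V(\zeta)t_n|\le t_n^{1/3}$ for infinitely many $n$, then $\xi=V(\zeta)$, and $1/d_1-\tau/d_2=0$ by Proposition \ref{limit}. Otherwise the jet of $G$ tends to zero. In both cases $\Theta_\infty\adj\hat\Theta\equiv_\zeta0$. Lemma \ref{rigid} gives $\Theta_\infty=\hat\Theta$. So $\Psi_\infty$ and $\hat\Theta$ differ by a diagonal right factor, and \eqref{rec} gives the claim.

2. Here $\mu_j=\mu_j^\xi$. By Lemma \ref{jets}(a), $\psi_j^\infty$ is divisible by $B_j^\xi$. Hence
\[
\Psi_\infty=\Theta_0\diag(T_1^\xi,T_2^\xi),
\]
where $\Theta_0$ is inner, has determinant $B_0^\xi$, and is positive definite at $i$. Let $\hat\Theta$ be a limit point of $\Theta^\xi(\cdot\,;y_n,t_n)$. Lemma \ref{jets}(b), with $d_j=T_j^\xi$, gives $\Theta_0\adj\hat\Theta\equiv_\zeta0$ whenever $V(\zeta)=\xi$. So $\Theta_0=\hat\Theta$, and \eqref{rec} gives the claim.

3. We may assume that, for each $\xi'\in\mathcal{V}$, the sign of $y_n-\xi't_n$ is constant. By Lemma \ref{jets}(a), each factor $B_0^{\xi'}$ divides one of the columns of $\Theta_\infty$. So $\Psi_\infty$ is an inner matrix $\Theta_0$ with determinant $B_{\mathcal V}$, multiplied on the right by a diagonal matrix. The diagonal entries of $\Theta_0(i)$ lie in $[B_{\mathcal V}(i),1]$. For $l\ne j$, Parseval's identity applied to the $j$th column gives
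\[
(\Theta_0)_{jj}(i)^2+4|(\Theta_0)_{lj}'(i)|^2\le1 .
\]
By \eqref{rec}, the limits of $|u\pm v|^2$ are at most $B_{\mathcal V}(i)^{-2}-1$. It remains to note that $|u|+|v|=\max|u\pm v|$.

4. If $\cZ=\emptyset$, then $u^+=v^+=0$ and part 1 applies. Conversely, let $\zeta\in\cZ$. For each $t$, the equation $f_y=U(\zeta)f$ has a nonzero bounded solution. By \eqref{sys}, $g=e^{\lambda vJ/2}f$ satisfies
\[
g_y=\Big(-\frac{ik}2\cos\varphi\,\sigma_3+\mathcal{O}(|u|+|v|)\Big)g .
\]
The diagonal system has no nonzero bounded solution, and its Green function is bounded by $e^{(\cE-|y-y'|)\im k/2}$. Hence $\|g\|_\infty\le C\sup_y(|u|+|v|)\,\|g\|_\infty$, with $C$ independent of $t$. So $\sup_y(|u|+|v|)\ge1/C$ for all $t$.
\end{proof}

\begin{theorem}\label{rate}
Suppose in addition that Assumption \ref{reg} holds. This is the case if $m_0\in H^{2,1}(\R)$ and $a$ has no real zeros. Then for all $y\in\R$ and $t\ge1$,
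\[
|u-u^+|+|v-v^+|+\big|x-x^+-2\mu\{V>y/t\}\big|\le C_\varepsilon\,t^{-1/p},
\]
where $p\in\{1,2,3\}$ is given by \eqref{p} with $\xi=y/t$.
\end{theorem}
\begin{proof}
By \eqref{E}, $\Psi=E\Theta^+\Lambda$, and $-\log\delta_2^\xi(i)=\mu\{V>\xi\}$. Substitute this into \eqref{rec} and apply Proposition \ref{err}.
\end{proof}

Parts 2 and 3 of Theorem \ref{main} describe the wave in the physical $(x,u)$-plane. Near each ray $x=\xi t$ it approaches a fixed translate of the multi-soliton formed by the eigenvalues of velocity $\xi$. Away from finitely many rays it is as small as we wish. The zero-free factor $\delta[\mu]$ of $a$, however singular it is on the real line, affects the limit only through shifts of the soliton parameters.

\end{document}
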